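# Nonlinear Landau damping for the Vlasov–Poisson system in $\mathbb R^3$: the Debye cloud of a point charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic stability of the stationary cloud by which a collisionless plasma in $\mathbb R^3$ screens a repulsive point charge of arbitrary strength. Small, localized, neutral perturbations give global solutions whose field decays at a polynomial rate and whose distribution function scatters. The interaction is the unscreened Coulomb force, and no symmetry is assumed. The result covers a class of large inhomogeneous equilibria with decreasing energy profiles and $|v|^{-4}$ tails, including the Poisson profile and Maxwellians with an arbitrarily small suprathermal halo. The linearized problem around these states has no explicit solution. We replace the solution formula by a gain of spatial decay and a Liouville theorem.

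## 1. Introduction

Two basic collective effects in a plasma are the damping of electric oscillations and the screening of foreign charges. The first is usually studied near homogeneous equilibria, while the second produces inhomogeneous ones. Here we consider both at once. Electrons moving in a fixed background of charge density $n_0(x)$ satisfy
$$
\partial_tf+v\cdot\nabla_xf-\nabla_x\Phi\cdot\nabla_vf=0,\qquad -\Delta\Phi=\int_{\mathbb R^3}f\,dv-n_0. \tag{1.1}
$$
The main example is $n_0=1-Q\delta_0$ with $Q>0$, a uniform ion background containing a fixed charge that repels electrons. The system has stationary solutions
$$
f_*=\mu(H),\qquad H=\tfrac12|v|^2+U(x),\qquad -\Delta U=n_*-n_0,\qquad n_*:=\int\mu(H)\,dv .
$$
With $f=f_*+g$ and $E=-\nabla(\Phi-U)$, the perturbation solves
$$
\partial_tg+v\cdot\nabla_xg+(E-\nabla U)\cdot\nabla_vg=-\mu'(H)\,v\cdot E,\qquad E=\nabla\Delta^{-1}\rho,\qquad \rho=\int g\,dv. \tag{1.2}
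$$

### 1.1. Main result

We write $\langle y\rangle=1+|y|$ and make two assumptions.

**(M)** $\mu\in C^\infty([0,\infty))$, $\mu'<0$, and $\int\mu(|v|^2/2)\,dv=1$. The function $y^{-2}\mu(1/y)$ extends smoothly to $y=0$ and is positive there.

**(U)** $U\in C^2(\mathbb R^3\setminus\{0\})$ and, for some $c_0,C>0$ and $j=1,2$,
$$
0<U\le C|x|^{-1}e^{-c_0|x|},\qquad x\cdot\nabla U\le-c_0U,\qquad |\nabla^jU|\le C(1+|x|^{-j})U .
$$

Assumption (M) holds for $\mu(H)=(1-\eta)(2\pi)^{-3/2}e^{-H}+\eta\pi^{-2}(1+2H)^{-2}$ with any $\eta\in(0,1]$. The value $\eta=1$ gives the Poisson equilibrium of [15]. The Debye cloud of a point charge satisfies (U) for every $Q>0$ (Lemma 2.1). In general $U$ need not be small or radial.

A *solution of class $a$* of (1.2) is one for which $E$ is continuous, $\langle x\rangle^a(|E|+|\rho|)$ is bounded on bounded time intervals, and $f$ is constant along characteristics. The field is then log-Lipschitz, so the characteristics are well defined. Let
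$$
[g_0]:=\sup_{x\ne0,\,v}\ \langle x\rangle^5\langle H\rangle^3\big(|g_0|+|\nabla_{x,v}g_0|\big).
$$

**Theorem 1.1.** *Assume (M) and (U). For every sufficiently small $\beta>0$ there are $a\in(2,3)$ and $\bar\varepsilon>0$ with the following property. If $[g_0]\le\varepsilon_0\le\bar\varepsilon$ and $\iint g_0\,dx\,dv=0$, then (1.2) has a global solution of class $a$ with initial data $g_0$. Every such solution satisfies*
$$
|E|\lesssim\frac{\varepsilon_0}{\langle t\rangle^{2+\beta/2}\langle x\rangle^{1-\beta}},\qquad
|\rho|\lesssim\frac{\varepsilon_0}{\langle t\rangle^{2+\beta/2}\langle x\rangle^{1+\beta}},\qquad
\|E(t)\|_{L^2}\lesssim\frac{\varepsilon_0}{\langle t\rangle^{3/2-\beta}}. \tag{1.3}
$$
*The distribution returns to the equilibrium locally,*
$$
|f-f_*|(t,x,v)\lesssim\varepsilon_0\langle v\rangle^{-5}\Big\langle\frac{\min(|v|,1)\,t}{\langle x\rangle}\Big\rangle^{-2}, \tag{1.4}
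$$
*and it scatters: $f(t,x+tv,v)$ converges as $t\to\infty$, locally uniformly on $\{v\neq0\}$.*

**Remark 1.2.** (1) To our knowledge, this is the first global-in-time nonlinear Landau damping theorem for an inhomogeneous equilibrium of the unscreened system in $\mathbb R^3$ with a nonzero background.

(2) The theorem does not cover the pure Maxwellian, attractive charges (which trap electrons), or perturbations with nonzero total charge. We do not prove uniqueness, which is why the estimates are stated for every solution. The constant $\bar\varepsilon$ comes from a compactness argument and is not effective.

### 1.2. Prior works

**1.2.1. Homogeneous equilibria.** Nonlinear Landau damping on the torus is due to Mouhot–Villani [18]. In $\mathbb R^3$ it was first proved for screened interactions [2, 11]. For the Coulomb force the Penrose condition degenerates at low frequencies, and weakly damped plasma oscillations appear [9, 3, 12, 16].

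Ionescu–Pausader–Wang–Widmayer [15] proved the first nonlinear result in that setting, for the Poisson equilibrium. Later work includes a shorter proof [19], the two-dimensional Poisson equilibrium [14], a Vlasov–Klein–Gordon model [20], and the three-dimensional Maxwellian [24]. All these equilibria are independent of $x$, so the linearized problem is solved by the Fourier transform.

**1.2.2. Inhomogeneous equilibria.** Here most results concern the linearized flow [6, 10, 23] or long but finite times [5, 8].

**1.2.3. Point charges.** The stability of a repulsive charge surrounded by a small cloud of finite mass was proved in [21, 22]. In that problem there is no background and no screening. Arroyo-Rabasa–Winter [1] constructed stationary screening clouds in a homogeneous plasma, and Höfer–Winter [13] derived the stopping power of a fast charge in the screened model.

### 1.3. Main ideas

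**1.3.1. Comparison with the homogeneous problem.** We use the Lagrangian formulation of [11, 15] and split the field into a static and an oscillatory part as in [15]. We compare $g$ with the linear response of the *homogeneous* plasma at infinity. Following [19], we control the plasma resonance through the first three velocity moments of the difference.

**1.3.2. A gain of spatial decay.** This difference is not small, since particles passing near the charge are deflected by large angles. However, only a fraction of about $|x|^{-2}$ of the particles arriving at $x$ have passed near the charge. We show that the resulting source has the same time decay as the field and better spatial decay. Consequently the global norm of the field is controlled by its size on a fixed ball.

The nonlinear terms also require the gradient of the field to decay faster than $t^{-3}$ when $|x|\approx t$. We obtain this from polynomial bounds on the scattering map.

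**1.3.3. Compactness and rigidity.** If the estimate on the fixed ball failed, a limit of time translates would be a nonzero solution of the linearized problem defined for all real times. This scheme is modeled on the Liouville method of Martel–Merle [17]. An argument going back to Beurling [4] reduces such a solution to a single mode.

Since $\mu'<0$, the plasma can only absorb energy from a mode. An undamped mode therefore does no net work on any particle. For fast particles this forces the X-ray transform of its field to vanish, as in the high-velocity method of Enss–Weder [7].

### 1.4. Organization

Section 2 sets up the problem and states the main proposition. Section 3 contains the estimates on characteristics. Sections 4 and 5 bound the sources and the field, and Section 6 proves the Liouville theorem. Section 7 completes the proofs.

## 2. Dynamics of the density and the main proposition

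### 2.1. The Debye cloud

**Lemma 2.1.** *Assume (M) and let $n_0=1-Q\delta_0$ with $Q>0$. Then there is a radial equilibrium satisfying (U).*

*Proof.* Let $n(U)=\int\mu(|v|^2/2+U)\,dv$, so that $c\min(U,1)\le1-n(U)\le CU$ for $U\ge0$. With $r=|x|$ and $y=rU$, the equation is
$$
y''=r\big(1-n(y/r)\big),\qquad y(0)=Q/4\pi .
$$
The functions $y(0)e^{-\sqrt Cr}$ and $y(0)$ are a subsolution and a supersolution, so there is a solution between them. It is positive, convex and bounded, hence decreasing. For $r\ge1$ we have $y''\ge cy$, which gives exponential decay. Multiplying $y''\le Cy$ by $y'$ and integrating from $r$ to $\infty$ gives $|y'|\le\sqrt Cy$. Now (U) follows from $rU'=y'-U$ and $U''=1-n(U)-2U'/r$. ∎

### 2.2. Norms

Fix a small $\beta>0$ and set
$$
\sigma=100\beta,\qquad\delta=\beta/10,\qquad p=2+\beta-\delta,\qquad\nu=1/100,\qquad q=1000/\beta .
$$
Implicit constants may depend on $\mu$, $U$ and $\beta$. From now on
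$$
r=\langle x\rangle,\qquad R=\langle t\rangle+|x|,\qquad\vartheta=\langle t\rangle/R,\qquad|v|_-=\min(|v|,1).
$$
Our weights are
$$
w_0=\langle t\rangle^{-p}r^{-1+\beta}\vartheta^{19/10},\qquad w_1=w_0r^{-2\beta},\qquad w_2=w_0r^{-\sigma},\qquad w_j^+=w_jr^{-\delta/2}.
$$
They decrease in $|x|$ with exponents less than $3$. Hence each of them dominates, up to a constant, its own Hardy–Littlewood maximal function in $x$.

Let $\omega(y)=y\log^{3/2}(8/y)$. We define $\|E\|_T$ as the infimum of those $M$ for which $E=S+\Re(e^{it}A)$ on $[0,T]\times\mathbb R^3$, with
$$
|A|\le Mw_0,\qquad|\nabla_{t,x}A|+|S|\le Mw_2,\qquad|S(t,x+y)-S(t,x)|\le Mw_2\,\omega(|y|)\quad(|y|\le1). \tag{2.1}
$$
In particular $|E|\le2Mw_0$, and $E$ has modulus of continuity $CMw_2\,\omega$ in $x$. Fields are assumed continuous unless truncated in time.

### 2.3. The problem with frozen characteristics

We call $\bar E$ *admissible* if, for some $T_0\le\infty$, it satisfies $\|\bar E\|_{T_0}\le\varepsilon$ and vanishes for $t>T_0$. Here $\varepsilon\ll\beta$. Given $(t,x,v)$ with $x\neq0$, let
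$$
X'=V,\qquad V'=\bar E(s,X)-\nabla U(X),\qquad (X,V)(t)=(x,v).
$$
By (U), $U\gtrsim|x|^{-c_0}$ near the origin. Since the energy stays bounded, characteristics never reach the origin. They are unique by Osgood's criterion for second order equations, because $\int_0(y\,\omega(y))^{-1/2}dy=\infty$, and the flow preserves measure.

Let $\gamma(s)=x-(t-s)v$, $\Psi=\mu'(H(X,V))V$ and $\Psi_0=\mu'(|v|^2/2)v$. For any field $E$, define
$$
g=g_0(X(0),V(0))-\int_0^t\Psi(s)\cdot E(s,X(s))\,ds,\qquad g^{lin}=-\int_0^t\Psi_0\cdot E(s,\gamma(s))\,ds. \tag{2.2}
$$
We study the linear problem
$$
\nabla\times E=0,\qquad\nabla\cdot E=\rho:=\int g\,dv. \tag{2.3}
$$
When $\bar E=E$, this is (1.2), and $f_*+g$ is constant along characteristics.

The moments $N_j=\int v^{\otimes j}(g-g^{lin})\,dv$, $j=0,1,2$, will be denoted collectively by $N$. Integrating the transport equations for $g$ and $g^{lin}$ in $v$ gives, for any $E$,
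$$
\partial_tN_0+\nabla\cdot N_1=0,\qquad\partial_tN_1+\nabla\cdot N_2=F:=(\bar E-\nabla U)\rho+(n_*-1)E. \tag{2.4}
$$

**Proposition 2.2.** *There are $\varepsilon,C>0$ such that the following holds. For every admissible $\bar E$ and every $g_0$ with $[g_0]<\infty$ and $\iint g_0=0$, problem (2.3) has a unique solution with $\|E\|_T<\infty$ for all $T$. This solution satisfies $\|E\|_\infty\le C[g_0]$.*

## 3. Preliminary estimates

Throughout this section $\bar E$ is admissible, so $|\bar E|\le2\varepsilon\langle s\rangle^{-p}$. Along a characteristic we write $h(s)=\sqrt{2H(X(s),V(s))}\ge|V(s)|$.

### 3.1. Estimates of characteristics

**Lemma 3.1.**

*(a) If $s\le s'$, then $|h(s)-h(s')|\le2\varepsilon\langle s\rangle^{1-p}$.*

*(b) Let $I=[s',s'']$, and assume $u:=h(s_1)\ge\langle s'\rangle^{1-p}$ for some $s_1\in I$. Let $s_0$ minimize $|X|$ on $I$. Then on $I$,*
$$
h\approx u,\qquad|X(s)|\approx|X(s_0)|+u|s-s_0| .
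$$
*If $\bar E=0$, no lower bound on $u$ is needed.*

*(c) For $\alpha>0$, $\int h\langle X\rangle^{-1-\alpha}ds\lesssim_\alpha1$.*

*(d) For $s\le s_1$, $|X(s)|\ge c\,h(s_1)(s_1-s)-C\langle X(s_1)\rangle$.*

*Proof.* Part (a) follows from $|h'|\le|\bar E|$.

In (b) we have $\int_I|\bar E|\le2\varepsilon u$, so $h\approx u$ and the upper bound on $|X|$ follows. By (U),
$$
(|X|^2/2)''\ge|V|^2+c_0U-|X||\bar E|\ge cu^2-|X||\bar E|.
$$
We integrate twice, starting from the minimum $s_0$. With $\tau=|s-s_0|$ this gives
$$
|X(s)|^2\ge|X(s_0)|^2+cu^2\tau^2-C\varepsilon u\tau\,(|X(s_0)|+u\tau),
$$
which is the lower bound.

For (c) on an interval $[0,s_1]$, define $s_*$ by $\langle s_*\rangle^{1-p}=\min(h(s_1),1)$. After $s_*$ we apply (b). Before $s_*$, (a) gives $h\lesssim\langle s\rangle^{1-p}$, which is integrable.

For (d), we may assume that $h(s_1)s_1\gg\langle X(s_1)\rangle$. Then (b) applies on $[s_1/2,s_1]$ and gives the claim there. Next, $|X|''\ge-|\bar E|$ because $x\cdot\nabla U\le0$. So $|X|$ differs from a convex function by at most $\int s|\bar E|\,ds\le1$. It follows that $|X(s)|\ge|X(s_1/2)|-2$ for $s\le s_1/2$. ∎

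The next lemma shows that scattering by the charge amplifies errors at most polynomially.

**Lemma 3.2.** *Let $t\ge t_1\ge2$, $\Lambda\ge2$, and $\Lambda^{-1}\le h(t_1)\le\Lambda$. Set*
$$
P=(t_1\Lambda)^{C_0}\exp(C\log^{3/4}t),
$$
*where $C_0$ is large and depends only on $U$. Suppose that a second characteristic lies within phase space distance $\eta\in[t^{-1},P^{-2}]$ of $(X,V)$ at time $t_1$. Then it lies within $P\eta$ on $[0,t_1]$.*

*Proof.* Let $u=h(t_1)$, and let $s_*$ be as in the previous proof. The energy bound gives $|X|\gtrsim\Lambda^{-C_1}$ for some $C_1=C_1(U)\ge1$.

Before $s_*$ we have $|X|\gtrsim1$ and $|\nabla^2U(X)|\lesssim h^2\lesssim\langle s\rangle^{-2}$. After $s_*$, (U) gives
$$
|\nabla^2U(X)|\lesssim u^2|X|^{-2}+\min(u^2,e^{-c_0|X|}),
$$
and Lemma 3.1(b) applies. With $y_0=C_2u^{-1}\log(2\Lambda)$ and $C_2=C_2(U)$ large, define
$$
\kappa(s)=\frac1{\langle s\rangle}+\frac1{\Lambda^{-2C_1}+|s-s_0|}+\frac1{u^{-1}+(|s-s_0|-y_0)_+}+\frac{\log^{3/4}t}{\langle s\rangle^{p/2}} .
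$$
Then $|\nabla^2U(X)|\lesssim\kappa^2$ and $|\kappa'|\lesssim\kappa^2$. Moreover
$$
\int_0^{t_1}\kappa\,ds\le C(U)\log(t_1\Lambda)+C\log^{3/4}t .
$$

Let $D$ be the difference of the two positions. We have $\omega(y)\lesssim(y+t^{-1})\log^{3/2}t$. Therefore $|D''|\lesssim\kappa^2(|D|+t^{-1})$ as long as $|D|\ll\min(1,|X|)$. Thus $e=|D'|+\kappa(|D|+t^{-1})$ satisfies $|e'|\le C(U)\kappa e$. Grönwall's inequality and a continuity argument complete the proof. ∎

### 3.2. The work done by the field

The weight $w_0$ is not integrable along lines. The oscillation of the field allows us to replace it by $w_1$, which is. Let $w_*=\langle t\rangle^{-p}r^{-1/2}\vartheta^{19/10}$.

**Lemma 3.3.** *Let $X$ be a path on $I\subset[0,T]$ with $|X'|\le\lambda$, where $\lambda\ge2$, and let $\psi$ be Lipschitz. With the weights evaluated at $(s,X(s))$,*
$$
\Big|\int_I\psi\cdot E(s,X)\,ds\Big|\lesssim\|E\|_T\Big\{\lambda^{\frac1{50}}\int_I|\psi|w_1+\lambda^{-1}\sup_I|\psi|w_*+\lambda^{-1}\int_{I\cap\{|X|\ge1\}}|\psi'|w_*\Big\}.
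$$

*Proof.* The part $S$ is bounded by $w_2\le w_1$. We split $A$ with a smooth cutoff in $r^\sigma/\lambda$. Where $r^\sigma\le2\lambda$, we have $w_0\lesssim\lambda^{1/50}w_1$. Where $r^\sigma\ge\lambda$, we integrate by parts against $e^{is}$. There the amplitude is bounded by $w_0\le\lambda^{-1}w_*$. Its derivative along the path, including the cutoff, is $O(\lambda w_2)=O(\lambda^{1/50}w_1)$. ∎

**Lemma 3.4.** *Let $0\le s'\le s_1\le t$, $I\subset[0,s']$, and $\langle X(s_1)\rangle\le\varrho$. Put*
$$
d_1=\langle|v|_-s_1/\varrho\rangle,\qquad d_2=\langle|v|_-(s_1-s')/\varrho\rangle .
$$
*Then $\int_Ih\,w_1\,ds\lesssim d_1^{-p}d_2^{-\beta/2}$, and*
$$
\Big|\int_I\Psi\cdot E(s,X)\,ds\Big|\lesssim\|E\|_t\,\langle v\rangle^{-6+\frac1{50}}d_1^{-p}d_2^{-\beta/2},\qquad|g_0(X(0),V(0))|\lesssim[g_0]\langle v\rangle^{-6}d_1^{-5}. \tag{3.1}
$$
*The same integral bounds hold for $(\gamma,\Psi_0)$ in place of $(X,\Psi)$.*

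*Proof.* Let $u=h(s_1)$. By Lemma 3.1(a), $\langle h\rangle\approx\langle u\rangle\gtrsim\langle v\rangle$ along the whole characteristic, and $u_-\tau\ge|v|_-\tau-1$ for $\tau\le s_1$. So Lemma 3.1(d) gives $\langle X\rangle\gtrsim d_2$ on $I$ and $\langle X\rangle\gtrsim d_1$ on $[0,s_1/2]$. This proves the bound on $g_0$. It also gives $\sup_Iw_*\lesssim d_1^{-p}d_2^{-\beta/2}$.

On $I\cap[s_1/2,s_1]$ we have $w_1\lesssim\langle s_1\rangle^{-p}d_2^{-\beta/2}\langle X\rangle^{-1-\beta/2}$, and we use Lemma 3.1(c). The same lemma treats $[0,s_1/2]$ if $d_1\lesssim1$. Otherwise, on that interval,
$$
\langle X\rangle\gtrsim us_1,\qquad h\le u+\langle s\rangle^{1-p},\qquad w_1\le\langle s\rangle^{1.9-p}\langle X\rangle^{-2.9-\beta}.
$$
Hence
$$
\int_0^{s_1/2}hw_1\,ds\lesssim(us_1)^{-2.9-\beta}\big(us_1^{2.9-p}+1\big)\lesssim d_1^{-p-\beta}.
$$
Since $d_2\le d_1$, this proves the first assertion.

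Finally we apply Lemma 3.3 with $\lambda\approx\langle u\rangle$. We have $|\Psi|\lesssim h\langle u\rangle^{-6}$. For $|X|\ge1$ we also have $|\Psi'|\lesssim\langle u\rangle^{-6}(he^{-c_0|X|/2}+|\bar E|)$, because $|\nabla U|\lesssim U\le h\sqrt U$ there. This gives (3.1). Straight lines satisfy Lemma 3.1 trivially, so the proof applies to them as well. ∎

## 4. Bounds on the source terms

**Proposition 4.1.** *Let $M=\|E\|_t+[g_0]$ and $|x-x'|\le1$. Then*
$$
|N(t,x)|\lesssim Mw_0^+,\qquad|N(t,x)-N(t,x')|\lesssim Mw_2^+,\qquad|F(t,x)|\lesssim Mw_2r^{-1}(1+|x|^{-2}). \tag{4.1}
$$
*Moreover,*
$$
|N(t,x)|\lesssim M\langle t\rangle^{-p}r^{-7/4}\qquad\text{if }t\ge r^q. \tag{4.2}
$$

We normalize $M=1$. Lemma 3.4 with $s_1=t$ gives
$$
|g|+|g^{lin}|\lesssim\langle v\rangle^{-6+\frac1{50}}\langle|v|_-t/r\rangle^{-p}. \tag{4.3}
$$
Since $p<3$, the moments of $g$ and $g^{lin}$ of order at most two are $O(r^p\langle t\rangle^{-p})$. This proves the bounds on $N$ when $r$ is bounded, so we assume that $r$ is large.

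### 4.1. The region $t\ge r^q$

Here (4.2) implies both bounds on $N$ in (4.1). Let $\tau_0=r^{100/\beta}\le t^{1/10}$. By (4.3) and Lemma 3.4, each of the following contributes $O(t^{-p}r^{-2})$ to $N$:

- the initial data;
- the velocities with $|v|\notin[r^{-10},r^{10}]$;
- the times $s\le t-\tau_0$, for the remaining velocities.

For the remaining velocities, let $s_1$ be the last time in $[t-\tau_0,t]$ at which $|\gamma(s)|\le r^\nu$. If there is none, let $s_1=t-\tau_0$. On $[s_1,t]$, a continuity argument gives
$$
|X-\gamma|+|V-v|+U(X)\lesssim\tau_0^2\big(t^{-2}+e^{-c_0r^\nu/2}\big)\lesssim r^{-1800/\beta}.
$$
We subtract the two integrands in (2.2) and use the modulus of continuity of $E$. This shows that $[s_1,t]$ contributes $O(t^{-p}r^{-2})$.

The lines that meet the ball of radius $r^\nu$ have directions in a cone of solid angle $O(r^{2\nu-2})$. For these we apply Lemma 3.4 on the times before $s_1$, with $\varrho\approx r^\nu$. They contribute $O(t^{-p}r^{p\nu+2\nu-2})$, and (4.2) follows.

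### 4.2. The region $t\le r^q$

Define
$$
\mathcal R=\max\Big(\frac r{\langle t\rangle},\frac{\langle t\rangle}r\Big),\qquad\Theta=R^{-3}(R/r)^{1/2}\vartheta^{-1/50}.
$$
Comparing exponents separately for $r\le\langle t\rangle$ and $r\ge\langle t\rangle$, we find
$$
\Theta\lesssim w_0^+,\qquad\Theta\lesssim w_2^+\langle t\rangle^\sigma\mathcal R^{-1/20}. \tag{4.4}
$$

Fix a large constant $K$. We call $v$ *scattered* if
$$
|\gamma(s)|\le K\min(\langle s\rangle,r)^\nu \tag{4.5}
$$
for some $s\in[0,t]$, and we let $s_1$ be the last such time. For the other velocities we put $s_1=0$.

**Step 1: times $s\ge s_1$.** We have $\min(\langle s\rangle,r)\gtrsim\langle s\rangle^{1/q}$. So for $K$ large, at points within distance $2$ of $\gamma(s)$,
$$
U+|\nabla U|+|\nabla^2U|\le\varepsilon'\langle s\rangle^{-10}\langle\gamma(s)\rangle^{-10},
$$
with $\varepsilon'$ as small as we wish. Since $p>2$, a continuity argument gives $|X-\gamma|+|V-v|\le1$ on $[s_1,t]$.

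To improve this, write $\vartheta_s=\vartheta(s,\gamma(s))$. For $\tau\ge s$ we have $R(s,\gamma(s))\le\langle v\rangle R(\tau,\gamma(\tau))$. Therefore
$$
\langle\tau\rangle^{1-p}\vartheta_\tau^{1/2}\lesssim\langle v\rangle^{1/2}\langle s\rangle^{1-p}\vartheta_s^{1/2}.
$$
We apply Lemma 3.3 to the $\bar E$ part of $X(s)-\gamma(s)=\int_s^t(\tau-s)(\bar E-\nabla U)\,d\tau$, using $\int\langle\gamma\rangle^{-1-\beta}d\tau\lesssim|v|^{-1}$. For $V-v$ we integrate the force directly, using $\int_0^\tau\langle\gamma\rangle^{-1/2}\lesssim(\tau/|v|)^{1/2}$ on dyadic time intervals. The result is
$$
|X-\gamma|\lesssim|v|_-^{-1}\langle v\rangle^{-12/25}\langle s\rangle^{1-p}\vartheta_s^{1/2},\qquad|V-v|+U(X)\lesssim|v|_-^{-1/2}\langle s\rangle^{-3/2}\vartheta_s^{1/2}.
$$

Now write the difference of the two integrands in (2.2) as
$$
\Psi_0\cdot\big(E(s,X)-E(s,\gamma)\big)+(\Psi-\Psi_0)\cdot E(s,X).
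$$
We use $|\Psi_0|\lesssim|v|\langle v\rangle^{-6}$, $\omega(y)\lesssim y^{1-\delta}$ and $w_0\le w_2\langle s\rangle^\sigma\vartheta^{-\sigma}$. This gives
$$
\langle v\rangle^2\big|\Psi\cdot E(s,X)-\Psi_0\cdot E(s,\gamma)\big|\lesssim\mathfrak b(v)\,\langle s\rangle^{-1-\beta/2}\,\widetilde w(s,\gamma(s)), \tag{4.6}
$$
where $\mathfrak b(v)=|v|_-^{-1/2}\langle v\rangle^{-17/5}$ and $\widetilde w=w_2\vartheta^{2/5}$.

Suppose first that $s\ge t/2$ or $t\le1$. The function $\mathfrak b$ is radial, decreasing and integrable, and $\widetilde w\le\langle s\rangle^{\delta/2}w_2^+$. So the $v$-integral of $\mathfrak b\,\widetilde w$ is bounded by a maximal function, hence by $C\langle t\rangle^{\delta/2}w_2^+(t,x)$. These times contribute $O(w_2^+)$.

Suppose next that $s\le t/2$ and $t\ge1$. We claim that
$$
0\le\phi(z)\le\langle z\rangle^{-3},\quad\int\phi\le1\qquad\Longrightarrow\qquad\int\mathfrak b(v)\,\phi(\gamma(s))\,dv\lesssim\Theta. \tag{4.7}
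$$
To see this, change variables to $z=\gamma(s)$. The region $|z-x|\ge r/2$ gives $O(t^{-3}\mathfrak b(r/t))$. On the complement, $\phi\lesssim r^{-3}$ and $|v|\lesssim r/t$. Both contributions are $O(\Theta)$.

We also have
$$
\widetilde w(s,z)\lesssim\langle s\rangle^{\delta-\sigma}\langle z\rangle^{-3}\min\big\{\langle z\rangle/\langle s\rangle,\ (\langle s\rangle/\langle z\rangle)^{1/4}\big\}. \tag{4.8}
$$
So (4.7) applies, and the times $s\in[s',t/2]$ contribute
$$
O\big(\Theta\,\langle s'\rangle^{-\sigma-2\beta/5}\big). \tag{4.9}
$$
For unscattered velocities the initial data contribute $O(\Theta)$. This follows from (4.7) if $t\ge1$, and from the maximal function bound if $t\le1$.

**Step 2: scattered velocities, times $s\le s_1$, and their initial data.** We use Lemma 3.4 with $\varrho\approx\min(\langle s_1\rangle,r)^\nu$.

If $s_1\ge t/2$ or $t\le1$, then $v$ lies in a cone of solid angle $O(\varrho^2r^{-2})$, and $|v|\gtrsim r/t$. The contribution is
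$$
\lesssim\varrho^5r^{-2}\langle t\rangle^{-p}\vartheta^{49/50}\lesssim w_2^+. \tag{4.10}
$$

Otherwise, suppose that $\langle s_1\rangle\approx\Sigma$ with $\Sigma$ dyadic, and put $u=r/t$. Then $|v|\approx u$, and $v$ lies in a tube of radius $O(\varrho/t)$ and length $O((u\Sigma+\varrho)/t)$. We have $u\Sigma+\varrho\lesssim\langle u\rangle\varrho\langle u_-\Sigma/\varrho\rangle$. So the contribution is
$$
\lesssim t^{-3}\langle u\rangle^{-3+\frac1{50}}\varrho^3\langle u_-\Sigma/\varrho\rangle^{1-p}\lesssim\Theta\,\varrho^{7/2}\Sigma^{-1/2}\lesssim\Theta\,\Sigma^{-1/3}. \tag{4.11}
$$

Summing over $\Sigma$, we have shown that $|N|\lesssim\Theta+w_2^+$. By (4.4) this proves the first bound in (4.1). It also proves the second, unless $t$ is large and $\mathcal R\lesssim\Lambda:=t^{20\sigma}$.

### 4.3. Differences in the region $\mathcal R\lesssim\Lambda$

By (4.4), it suffices to bound $N(t,x)-N(t,x')$ by $O(w_2^++\Theta t^{-\sigma})$. Set
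$$
c_2=10^{-3},\qquad t_1=t^{c_1},\qquad t_2=t^{1-c_2},\qquad Z=t^{1-c_2/2}.
$$
Here $c_1>0$ is small depending only on $U$, and $\beta\ll c_1$. Let $P$ be as in Lemma 3.2, with $\Lambda$ enlarged by a constant factor. The choice of $c_1$ makes each of the fixed powers $P^C$ below $O(t^{c_2/10})$.

For each $s$ we use $z=\gamma(s)$ as the integration variable in place of $v$. The initial data are treated as the slice $s=0$. Let $\mathcal D$ be the set of $(s,z)$ satisfying two conditions:

- $s\le t_2$ and $|z|\le Z$;
- the line through $(s,z)$ and $(t,x)$ does not satisfy (4.5), with constant $2K$, at any time in $[\max(s,t_1),t]$.

We use this same set for both $x$ and $x'$.

**Step 1: the complement of $\mathcal D$.** For either endpoint, define $s_1$ using the constant $3K$ in (4.5). If $s\le s_1<t_1$, then $|v|\approx r/t$ and $|z|\lesssim\Lambda t_1$, so $(s,z)\in\mathcal D$. Hence a point outside $\mathcal D$ falls into one of three cases.

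*(i) $s\ge s_1$ and $s\ge t_2$.* By Step 1 of Section 4.2, and in particular (4.9), the contribution is $O(w_2^++\Theta t^{-\sigma})$.

*(ii) $s_1\le s\le t_2$ and $|z|>Z$.* Here (4.8) gains the factor $(t_2/Z)^{1/4}\le t^{-\sigma}$. The initial data gain at least as much.

*(iii) $s\le s_1$ and $s_1\ge t_1$.* Here we take absolute values and use the first assertion of Lemma 3.4. We have $w_0=w_1\langle X\rangle^{2\beta}$ and $\langle X\rangle\lesssim t\Lambda\langle h\rangle$. So we recover (4.10) and (4.11) with a loss of at most $t^\sigma$. The total is $O(t^{-7/2}+\Theta t^\sigma t_1^{-1/3})=O(\Theta t^{-\sigma})$.

**Step 2: the set $\mathcal D$.** Fix $(s,z)\in\mathcal D$, and let $v=(x-z)/(t-s)$ and $v'=(x'-z)/(t-s)$. Both speeds are comparable to $r/t$, and $|v-v'|\lesssim t^{-1}$. Denote the two lines by $\gamma_1,\gamma_2$ and the two characteristics by $X_1,X_2$.

Let $D=(X_1-\gamma_1)-(X_2-\gamma_2)$, so that $D(t)=D'(t)=0$. For $\tau\ge\max(s,t_1)$, both characteristics stay within distance $1$ of their lines, and $|\gamma_1-\gamma_2|\lesssim\tau/t$. Hence
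$$
|D''|\lesssim(\log t)^{3/2}\,\tau^{-p}\langle\gamma_1\rangle^{-1-\beta}\,\big(|D|+\tau/t\big).
$$
We have $\int\langle\gamma_1\rangle^{-1-\beta}d\tau\lesssim\Lambda$ and $\Lambda(\log t)^{3/2}\ll t_1$. Integrating twice therefore gives $|D|+|D'|\lesssim\Lambda^2/t$.

If $s<t_1$, we continue from time $t_1$ down to $s$ with Lemma 3.2. It applies because $h(t_1)\approx r/t$, by Lemma 3.1(a). In all cases, at time $s$,
$$
|X_1-X_2|+|V_1-V_2|\lesssim P^C/t,\qquad|X_1-z|+|\nabla U(X_1)|\lesssim P^C.
$$

The Jacobian $(t-s)^{-3}$ is the same for $x$ and $x'$. So when $x$ is replaced by $x'$, the integral over $\mathcal D$ changes by at most a constant times
$$
P^Ct^{-4+\delta}\Big(1+\int_0^{t_2}\int_{|z|\le Z}w_0(s,z)\,dz\,ds\Big)\lesssim P^Ct^{-4+\delta}\,t_2^{9/10}Z^{1/10+\beta}\lesssim t^{-3-c_2/2}.
$$
The term $1$ accounts for the initial data. The right side is $O(\Theta t^{-\sigma})$, which proves the second bound in (4.1).

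### 4.4. The force term

By (4.3) and (U),
$$
|\nabla U||\rho|+|n_*-1||E|\lesssim\langle t\rangle^{-p}e^{-cr}(1+|x|^{-2}).
$$
It remains to bound $\bar E\rho$. We claim that $\int|g^{lin}|\,dv\lesssim\langle t\rangle w_0$. For $s\ge t/2$ this follows from the maximal function bound. For $s\le t/2$ we use $w_0(s,y)\le\langle s\rangle^{1.9-p}\langle y\rangle^{-2.9+\beta}$, whose average at scale $t$ around $x$ is $O(\langle s\rangle^{1.9-p}R^{-2.9+\beta})$.

Together with the bound on $N_0$, this gives $|\bar E\rho|\lesssim\langle t\rangle w_0^2\lesssim w_2/r$. The proof of Proposition 4.1 is complete. ∎

## 5. Bounds on the electric field

Given $E$, and hence $N$ and $F$, we define $E'=\mathcal T(E,g_0)$ as the solution of
$$
\nabla\times E'=0,\qquad\nabla\cdot E'=N_0+\int g^{lin}[E']\,dv. \tag{5.1}
$$
Problem (2.3) is then equivalent to $E=\mathcal T(E,g_0)$.

### 5.1. The homogeneous resolvent

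Let $\mathfrak n(u)=2\pi\int_{u^2/2}^\infty\mu(H)\,dH$ be the one-dimensional marginal of the equilibrium at infinity. Let $\lambda$ be the Laplace variable, and denote Fourier–Laplace transforms by a tilde. With $\rho'=\nabla\cdot E'$, (5.1) becomes
$$
\big(1+|\xi|^{-2}\mathcal K(\lambda/|\xi|)\big)\widetilde{\rho'}=\widetilde N_0,\qquad\mathcal K(z)=\int_0^\infty e^{-zy}y\,\widehat{\mathfrak n}(y)\,dy=\int_{\mathbb R}\frac{-u\,\mathfrak n'(u)}{z^2+u^2}\,du. \tag{5.2}
$$
This is a Volterra equation, and it determines each Littlewood–Paley piece $P_kE'$, $k\in2^{\mathbb Z}$, uniquely.

By (M), $\mathfrak n$ has an asymptotic expansion in powers of $(1+u^2)^{-1}$ with positive leading coefficient. Each such power has Fourier transform $e^{-|y|}$ times a polynomial in $|y|$. So $\widehat{\mathfrak n}$ is smooth on $[0,\infty)$ and rapidly decreasing, with $\widehat{\mathfrak n}(0)=1$ and $\widehat{\mathfrak n}'(0^+)=-a_0<0$. It follows that
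$$
\theta(z):=(1+z)^2\mathcal K(z)=1+(2-2a_0)z^{-1}+O(z^{-2})
$$
is smooth on $\{\Re z\ge0\}\cup\{\infty\}$.

Moreover, $\mathcal K$ takes no value in $(-\infty,0]$. For $\Re z>0$ this follows from the last formula in (5.2). On the imaginary axis, $\mathcal K(0)>0$ and $\Im\mathcal K(iu)=\pi\mathfrak n'(u)\neq0$ for $u\neq0$.

For dyadic $\kappa$ and $k$, define
$$
G_{\kappa,k}(t,x)=\kappa k^3\langle\kappa t\rangle^{-20}\langle kx\rangle^{-20}\mathbf 1_{t\ge0}.
$$
The value $\kappa=\infty$ denotes averaging in $x$ only. Fix a small $k_0>0$.

**High frequencies.** For $k>k_0$ and $\lambda=i\tau$, the symbol $(1+|\xi|^{-2}\mathcal K)^{-1}-1$ is of order $-2$ in $(\tau,\xi)$. Hence
$$
|P_k\rho'-P_kN_0|\lesssim k^{-2}G_{k,k}*|P_kN_0|. \tag{5.3}
$$

**Low frequencies.** Let $\rho_0=\int g_0\,dv$ and $J_0=\int vg_0\,dv$. We multiply (5.2) by $(\lambda+|\xi|)^2$ and use (2.4). This gives
$$
\widetilde{E'}=-\frac{i\xi}{|\xi|^2}\,\mathfrak m\,\Big[|\xi|^2\widetilde N_0-2i|\xi|\,\xi\cdot\widetilde N_1-\xi^{\otimes2}\!:\!\widetilde N_2-i\xi\cdot(\widetilde F+\widehat J_0)+(\lambda+2|\xi|)\widehat\rho_0\Big], \tag{5.4}
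$$
where
$$
\mathfrak m=\big((\lambda+|\xi|)^2+\theta(\lambda/|\xi|)\big)^{-1}.
$$

**Lemma 5.1.** *Let $k\le k_0$, and let $\varphi$ be smooth and supported in an annulus. The kernel of $\mathfrak m\,\varphi(\xi/k)$ has the form $\mathbf 1_{t\ge0}(e^{it}b_++e^{-it}b_-+b_0)$. For $t>0$,*
$$
|b_\pm|\lesssim\frac{\log(1/k)}k\,G_{k,k},\qquad|\nabla_{t,x}b_\pm|+|\nabla^2_{t,x}b_\pm|+|b_0|+|\nabla_{t,x}b_0|\lesssim\sum_{k\le\kappa\le1}G_{\kappa,k}.
$$

*Proof.* The kernel is causal, because $\mathfrak m$ is holomorphic and bounded for $\Re\lambda>0$. Put $\lambda=i\tau$. For $|\tau|\approx1$,
$$
\mathfrak m^{-1}=1-\tau^2+2i|\xi|\big(\tau-(1-a_0)/\tau\big)+O(|\xi|^2).
$$
Since $a_0>0$, it follows that $|\mathfrak m^{-1}|\gtrsim|\tau\mp1|+k$ near $\tau=\pm1$. For $|\tau|\le3/4$ we have $|\mathfrak m^{-1}|\gtrsim1$, because $\theta$ does not vanish and $\theta(\infty)=1$.

We decompose dyadically according to $|\tau\mp1|+k\approx\kappa$ near $\pm1$, and according to $|\tau|+k\approx\kappa$ near $0$. The pieces have size $\kappa^{-1}$ and $1$, respectively. These bounds persist after applying any powers of $\kappa\partial_\tau$ and $k\nabla_\xi$. So their kernels are $e^{\pm it}O(\kappa^{-1}G_{\kappa,k})$ and $O(G_{\kappa,k})$. Each derivative of an amplitude gains a factor $\kappa$.

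For large $|\tau|$ we have $\mathfrak m=(\lambda+1)^{-2}+O(|\lambda|^{-3})$, with symbol bounds. The kernel of this part and its first derivatives are $O(G_{1,k})$. Summing over $\kappa$ proves the lemma. ∎

### 5.2. Weighted bounds

For a weight $W$, let $W_k(t,x)$ denote its value at time $t$ and radius $|x|+1/k$.

**Lemma 5.2.** *Let $W\in\{w_0^+,w_2^+\}$, $k\le\kappa\le\infty$, and $F_0=w_2r^{-1}(1+|x|^{-2})$. Extend these functions by zero to $t<0$. Then $G_{\kappa,k}*W\lesssim W_k$. If $k\le1$, then also*
$$
G_{\kappa,k}*F_0\lesssim(w_2^+)_k,\qquad k^{-1}G_{k,k}*F_0\lesssim(w_0^+)_k .
$$

*Proof.* Write $W=\langle t\rangle^{-p}r^{-b}\vartheta^{1.9}$, where $b+1.9<3$. The times $s\ge t/2$ contribute $O(W_k)$, by averaging in $x$. For $s\le t/2$ we use $W(s,y)\le\langle s\rangle^{1.9-p}\langle y\rangle^{-b-1.9}$. For $t\ge1$ these times contribute
$$
\lesssim t^{1.9-p}(r+1/k)^{-b-1.9}\langle kt\rangle^{-10}\lesssim W_k .
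$$
The first bound on $F_0$ follows in the same way, since its singularity at the origin is integrable.

For the last bound, note that $k^{-1}F_0\lesssim w_0^+$ where $|y|\ge1/k$. The mass of $F_0(s,\cdot)$ in $\{|y|\le1/k\}$ is
$$
O\big(\langle s\rangle^{-p}\min(1/k,\langle s\rangle)^{1+\beta-\sigma}\big),
$$
which is integrable in $s$ uniformly in $k$. So this region contributes $\langle kx\rangle^{-20}$ times $O(t^{-p}k^{1-\beta+\sigma}+k^3(kt)^{-20})$ if $kt\ge1$, and $\langle kx\rangle^{-20}$ times $O(k^3)$ if $kt\le1$. Both are $O((w_0^+)_k)$. ∎

**Proposition 5.3.** *Let $M=\|E\|_T+[g_0]$ and $E'=\mathcal T(E,g_0)$.*

*(a) $E'$ has a decomposition satisfying (2.1), with $M$ replaced by $CMr^{-\delta/4}$ and $\omega(y)$ replaced by $y\log(8/y)$. Moreover $|\rho'|\lesssim Mw_2r^{-\delta/4}$, and $|A|\lesssim_TMw_2r^{-\delta/4}$ if $T<\infty$.*

*(b) For every $\eta>0$ there are $L$ and $C_\eta$ such that*
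$$
\|E'\|_T\le\eta M+C_\eta\sup_{t\le T,\ |x|\le L}\langle t\rangle^p|E'(t,x)|.
$$

*(c) For each $L$, the functions $M^{-1}\langle t\rangle^pE'$ are uniformly equicontinuous on $[0,T]\times\{|x|\le L\}$. The modulus is independent of $T$, $\bar E$, $E$ and $g_0$.*

*Proof.* (a) Normalize $M=1$. The kernel of $P_k$ has mean zero. Summing the difference bound in (4.1) along segments therefore gives
$$
\min(k,1)\,|P_kN|\lesssim w_2^+ .
$$
By (5.3) and Lemma 5.2, $|P_k\rho'|\lesssim w_2^+$ for $k>k_0$. So the high frequency part of $E'$ is $O(w_2^+)$, with modulus of continuity $Cw_2^+\,y\log(8/y)$. We include it in $S$. Summing (5.3) also shows that the high frequency part of $\rho'$ is $O(w_2^+)$.

For $k\le k_0$, (5.4) expresses $P_kE'$ as convolutions of the kernels of Lemma 5.1 with $kP_kN$ and $P_kF$, plus data terms. We put the terms containing $b_\pm$ into $A$ and those containing $b_0$ into $S$, and take real parts. Leaving aside the data terms, Proposition 4.1 and Lemma 5.2 give
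$$
|A|\lesssim\sum_{k\le k_0}\log(1/k)\,(w_0^+)_k\lesssim w_0^+\log^2(2r),
$$
$$
|\nabla_{t,x}A|+|S^{low}|+|\nabla_xS^{low}|\lesssim\sum_{k\le k_0}\log(1/k)\,(w_2^+)_k\lesssim w_2^+\log^2(2r).
$$
In $\partial_tA$, the boundary term at $s=t$ is an average in $x$, covered by the case $\kappa=\infty$ of Lemma 5.2.

It remains to treat the data. Neutrality gives $|P_kJ_0|+k^{-1}|P_k\rho_0|\lesssim k^3\langle kx\rangle^{-5}$. The factor $\lambda$ in (5.4) puts one time derivative on the kernel. So by Lemma 5.1 the data contribute $O(R^{-3}\log 2R)$ to $A$. They contribute $O(\langle t\rangle^{-1}R^{-3}\log2R)$ to $\nabla_{t,x}A$, $S$ and $\nabla_xS$. These bounds are acceptable.

The low frequency part of $\rho'$ is bounded by $|\nabla_xA|+|\nabla_xS^{low}|$. The last assertion of (a) follows by integrating $\partial_tA$ from $t=0$.

(b) Let $\chi$ be a smooth cutoff equal to $1$ for $|x|\le L/2$ and supported in $|x|\le L$. Write
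$$
E'=\big[\chi E'+(1-\chi)S\big]+\Re\big(e^{it}(1-\chi)A\big).
$$
By (a), the terms containing $1-\chi$ have norm $O(ML^{-\delta/4})$. For $\chi E'$ we use (a) on very small increments $y$, where $y\log(8/y)\ll\omega(y)$. On the other increments we use the supremum.

(c) By (a), $|P_kE'|\lesssim M\langle t\rangle^{-p}\min(k^{1/2},k^{-1/2})$. Also
$$
\partial_t\rho'=-\nabla\cdot\Big(N_1+\int v\,g^{lin}[E']\,dv\Big),
$$
and by (4.3) the current in parentheses is $O(Mr^p\langle t\rangle^{-p})$. Hence each $P_kE'$ is locally Lipschitz in $(t,x)$ with constant $O_{k,L}(M\langle t\rangle^{-p})$. This proves (c). ∎

## 6. A Liouville theorem for the linearized flow

In this section $\bar E=0$, time ranges over $\mathbb R$, and fields may be complex. Let
$$
|E|_{\mathcal E}=\sup_x\ r^{8/5}\Big(|E(x)|+\sup_{|y|\le1}\frac{|E(x+y)-E(x)|}{\omega(|y|)}\Big).
$$
Suppose that $\sup_{s\le t}|E(s)|_{\mathcal E}<\infty$ for every $t$. We define $g$ and $g^{lin}$ by (2.2), without data and with the integrals starting from $-\infty$. These integrals converge absolutely by Lemma 3.1(c). We define $N$ and $F$ as before. Let $\mathcal T_\infty E$ be the field obtained from $N$ and $F$ by the convolution formulas of Section 5, without the data terms.

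If $\sup_{s\le t}|E(s)|_{\mathcal E}\le1$, then up to time $t$,
$$
|N|\lesssim r^{-7/4},\qquad|F|\lesssim e^{-cr}(1+|x|^{-2}). \tag{6.1}
$$
The bound on $F$ holds because $\rho$ is bounded. For $N$, take $t=0$ and apply (4.2) at time $T$ to the field $T^{-p}\chi(x/T)E(s-T,x)$, where $\chi$ is a cutoff. This field has bounded norm $\|\cdot\|_T$, with $A=0$. Letting $T\to\infty$ gives (6.1).

By (5.3) and Lemma 5.1, any sources satisfying (6.1) produce a field $E'$ with
$$
|E'(x)|+\sup_{|y|\le1}\frac{|E'(x+y)-E'(x)|}{|y|\log(8/|y|)}\lesssim r^{-5/3}. \tag{6.2}
$$

We call $E$ an *eternal solution* if $E=\mathcal T_\infty E$ and (2.3) holds. This class is linear and invariant under time translations. It is closed under locally uniform limits with uniform bounds.

**Proposition 6.1.** *Let $\eta\ge0$. An eternal solution satisfying $|E(t)|_{\mathcal E}\lesssim e^{\eta t}$ on $\mathbb R$ vanishes.*

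*Proof.* **Step 1: reduction to one mode.** Assume that $E\neq0$. Choose $\tau$ in the support of the time Fourier transform of $e^{-\eta t}E(\cdot,x)$, for some $x$. Let $\psi_n$ be Schwartz functions with $\widehat\psi_n=1$ near $\tau$ and $\operatorname{supp}\widehat\psi_n\subset[\tau-1/n,\tau+1/n]$. Then
$$
E_n=e^{\eta t}\big(\psi_n*_t(e^{-\eta t}E)\big)
$$
is a nonzero eternal solution. We normalize it so that $\sup_te^{-\eta t}|E_n(t)|_{\mathcal E}=1$.

The bound (6.2) improves both the spatial decay and the modulus of continuity. So, as in Proposition 5.3(b), $e^{-\eta t}|E_n|\ge c$ at some point with $|x|\le L$, where $c$ and $L$ do not depend on $n$. We translate that point to $t=0$.

Let $\lambda=\eta+i\tau$. By Bernstein's inequality, $|\partial_t(e^{-\lambda t}E_n)|\lesssim1/n$. So a subsequence converges locally uniformly to a nonzero eternal solution of the form $e^{\lambda t}E(x)$. Here $E\in L^2$ and $E=-\nabla\phi$ with $|\phi|\lesssim r^{-3/5}$.

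**Step 2: the case $\lambda=0$.** Now $g=\mu'(H)\phi$, so
$$
-\Delta\phi+\Big(\int|\mu'(H)|\,dv\Big)\phi=0 .
$$
The maximum principle gives $\phi=0$, a contradiction.

**Step 3: the energy identity.** Let $\lambda\ne0$. For $\Re\zeta\ge0$ and $\zeta\ne0$, define
$$
g_\zeta=-\mu'(H)\int_{-\infty}^0e^{\zeta s}V\cdot E(X)\,ds,\qquad J_\zeta=\int vg_\zeta\,dv .
$$
The part of $J_\zeta$ coming from $g^{lin}$ is the multiplier $\zeta|\xi|^{-2}\mathcal K(\zeta/|\xi|)$ applied to $E$. This multiplier is $O(|\zeta|^{-1})$. The rest of $J_\zeta$ is $O(r^{-7/4})$ uniformly in $\zeta$, by (6.1). By dominated convergence, $\zeta\mapsto J_\zeta$ is continuous with values in $L^2$.

The continuity equation says that $\lambda E+J_\lambda$ is divergence free. Since $E$ is a gradient,
$$
\langle J_\lambda,E\rangle=-\lambda\|E\|_{L^2}^2. \tag{6.3}
$$
On the other hand, $(\zeta+\mathcal L)g_\zeta=|\mu'(H)|\,v\cdot E$, where $\mathcal L=v\cdot\nabla_x-\nabla U\cdot\nabla_v$. The operator $\mathcal L$ generates a unitary group on $L^2(|\mu'(H)|^{-1}dx\,dv)$. Hence for $\Re\zeta>0$,
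$$
\Re\langle J_\zeta,E\rangle=\Re\zeta\iint\frac{|g_\zeta|^2}{|\mu'(H)|}\,dx\,dv. \tag{6.4}
$$
If $\Re\lambda>0$, then (6.3) and (6.4) force $E=0$.

There remains the case $\lambda=i\tau\neq0$. Take $\zeta=\alpha+i\tau$ with $\alpha\downarrow0$. By (6.3), the right side of (6.4) tends to zero.

Let $B$ be a compact subset of $\{x\neq0\}\times\mathbb R^3$. By Lemma 3.1(b), each characteristic spends a time $O_B(1)$ in $B$. The flow preserves measure, so the right side of (6.4) is at least
$$
c_B\int_0^\infty e^{-2t'}\int_B\Big|\int_{-\infty}^{t'/\alpha}e^{\zeta s}V\cdot E(X)\,ds\Big|^2dx\,dv\,dt',
$$
where $(X,V)(0)=(x,v)$. The inner integral converges as $\alpha\to0$, by dominated convergence. Fatou's lemma and continuity in $(x,v)$ then show that every characteristic satisfies
$$
0=\int_{\mathbb R}e^{i\tau s}V\cdot E(X)\,ds=i\tau\lim_{T\to\infty}\int_{-T}^Te^{i\tau s}\phi(X(s))\,ds. \tag{6.5}
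$$

**Step 4: fast particles.** Let $e$ be a unit vector, and let $y_1+\mathbb Re$ and $y_2+\mathbb Re$ be two lines that miss the origin. Let $X_j$ start from $(y_j,ue)$ at $s=0$, with $u$ large. Then
$$
|X_j(s)-y_j-use|\lesssim|s|/u .
$$
One integration by parts shows that the times $|s|\ge u$ contribute $O(u^{-6/5})$ to the last integral in (6.5). We subtract the two identities, multiply by $u$, and put $\ell=us$. This gives
$$
\int_{|\ell|\le u^2}e^{i\tau\ell/u}\big[\phi(X_1)-\phi(X_2)\big]\,d\ell=O(u^{-1/5}).
$$
The integrand is $O(\langle\ell\rangle^{-8/5})$. Letting $u\to\infty$ and then differentiating in $y_1$, we obtain $\int_{\mathbb R}E(y+\ell e)\,d\ell=0$. By continuity this holds for all $y$ and $e$.

Averaging over $e$ gives $|x|^{-2}*E=0$, that is, $|\nabla|^{-1}E=0$. Since $E\in L^2$, we conclude that $E=0$, which is again a contradiction. ∎

## 7. Proof of Theorem 1.1

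### 7.1. Proof of Proposition 2.2

**Step 1: existence and an exponential bound.** By Proposition 5.3(c), the supremum in Proposition 5.3(b) is bounded by the same supremum up to time $T-\tau_0$, plus an arbitrarily small multiple of $M$, if $\tau_0>0$ is small. For $T\le\tau_0$ we use $E'(0)=\nabla\Delta^{-1}\rho_0$ instead. Together with Proposition 5.3(a), this gives
$$
\|\mathcal T(E,g_0)\|_T\le\tfrac12\|E\|_T+C\|E\|_{T-\tau_0}+C[g_0],
$$
with the convention $\|E\|_T=0$ for $T<0$.

So $\mathcal T(\cdot,g_0)$ is a contraction in the norm $\sup_Te^{-\Gamma T}\|E\|_T$ for large $\Gamma$. The same holds on each bounded time interval. This gives existence and uniqueness, together with
$$
\|E\|_T\le Ce^{\Gamma T}[g_0],\qquad\|E\|_T\le C\sup_{t\le T}b(t)+C[g_0],\qquad b(t):=\langle t\rangle^p\sup_{|x|\le L}|E(t,x)|. \tag{7.1}
$$
The second inequality is Proposition 5.3(b). The constants $C$, $\Gamma$ and $L$ are uniform over admissible $\bar E$.

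**Step 2: the uniform bound.** Suppose that the bound fails for every $\varepsilon$ and $C$. Then there are admissible fields $\bar E_n$ of size $\varepsilon_n\to0$, data with $[g_{0,n}]=1$, and solutions $E_n$ with $\sup_tb_n(t)\to\infty$.

Choose $\alpha_n\in(0,1/n]$ so small that the maximum of $b_n(t)e^{-\alpha_nt^2}$ tends to infinity. Let it be attained at $t_n$. The exponential bound in (7.1) implies that $t_n\to\infty$ and that $\eta_n:=2\alpha_nt_n$ is bounded. After passing to a subsequence, $\eta_n\to\eta\ge0$. By maximality and (7.1),
$$
\|E_n\|_{t_n+t}\le Cb_n(t_n)\,e^{\eta_nt+\alpha_nt^2}+C\qquad(t\ge-t_n). \tag{7.2}
$$

We translate time by $t_n$ and multiply all quantities by $\langle t_n\rangle^p/b_n(t_n)$. By Proposition 5.3(c), a subsequence of the resulting fields converges locally uniformly on $\mathbb R\times\mathbb R^3$. The limit $E$ satisfies $\sup_{|x|\le L}|E(0,x)|=1$.

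On bounded time intervals the characteristics converge to those of $-\nabla U$. By Lemma 3.4, the contributions of the initial data and of the distant past are uniformly small for fixed $(t,x,v)$ with $v\ne0$. So $g$ and $g^{lin}$ converge pointwise. By (4.3) and dominated convergence, so do $\rho$, $N$ and $F$, and the limit satisfies (2.3). By (4.2), (4.3) and (7.2), the limiting sources satisfy (6.1) with an extra factor $e^{\eta t}$.

We can also pass to the limit in the convolution formulas of Section 5. Each frequency piece converges by dominated convergence, since its kernel decays rapidly. The sum over $k$ converges uniformly in $n$, by the bounds in the proof of Proposition 5.3. The data terms tend to zero.

Hence (6.2) gives $|E(t)|_{\mathcal E}\lesssim e^{\eta t}$. The limits of $g$ and $g^{lin}$ are therefore the absolutely convergent integrals of Section 6. So $E$ is a nonzero eternal solution, which contradicts Proposition 6.1. ∎

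### 7.2. Global existence

Let $a=\frac{29}{10}-\beta+\sigma+\frac\delta4$, so that $w_2r^{-\delta/4}\approx r^{-a}$ on bounded time intervals. The set of continuous fields with $\|\bar E\|_\infty\le\varepsilon$ is convex and closed under locally uniform convergence. If $C\varepsilon_0\le\varepsilon$, the solution map $\bar E\mapsto E$ of Proposition 2.2 preserves this set.

Its image is relatively compact, by Proposition 5.3(c). The map is continuous: characteristics depend continuously on $\bar E$, (4.3) justifies passing to the limit in (2.3), and the solution of (2.3) is unique. The Schauder–Tychonoff theorem gives a fixed point, which solves (1.2). It is of class $a$ by Proposition 5.3(a).

### 7.3. Decay

Consider any solution of class $a$. Local elliptic estimates show that, on bounded time intervals, $E$ has modulus of continuity $C_Tr^{-a}y\log(8/y)$. Therefore $t\mapsto E(t)$ is continuous in the norm imposed on $S$ in (2.1). Also $\|E\|_0\lesssim\varepsilon_0$, by neutrality.

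Suppose that $\|E\|_T\le\varepsilon$. We apply Proposition 2.2 with $\bar E=\mathbf 1_{t\le T}E$ and obtain $\|E\|_T\le C\varepsilon_0$, with the decomposition of Proposition 5.3(a). We extend this decomposition past $T$ by keeping $A$ constant in time. This shows that $\|E\|_{T'}\le C'\varepsilon_0\le\varepsilon$ for $T'$ slightly larger than $T$, with a step size that is uniform on bounded time intervals.

Hence $\|E\|_\infty\lesssim\varepsilon_0$. The bounds (1.3) follow from Proposition 5.3(a) and $\|w_0(t)\|_{L^2}\lesssim\langle t\rangle^{-3/2+\delta}$. The bound (1.4) follows from (4.3).

### 7.4. Scattering

Let $(x,v)$ range over a compact subset of $\{v\ne0\}$, and fix a large $t_0$. For $t\ge t_0$, write the characteristic through $(x+tv,v)$ at time $t$ as $x+sv+Y_t(s)$.

For $s\ge t_0$, the force near the line $x+sv$ is $O(s^{-3+\delta})$, with modulus of continuity $O(s^{-3}y\log(8/y))$. Hence $|Y_t(s)|+s|Y_t'(s)|\lesssim s^{-1+\delta}$. For $t'\ge t$, the difference $D=Y_{t'}-Y_t$ satisfies, on $[t_0,t]$,
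$$
|D(s)|+|D'(s)|\lesssim t^{-1+\delta}+\log t\int_s^t\tau^{-2}\big(|D(\tau)|+t^{-1}\big)\,d\tau .
$$
If $t_0$ is large enough, Grönwall's inequality gives $|D|+|D'|\lesssim t^{-1/2}$. So the position and velocity at time $t_0$ converge uniformly as $t\to\infty$. Since $f$ is constant along characteristics and $f(t_0)$ is continuous, $f(t,x+tv,v)$ converges uniformly on the compact set. This completes the proof of Theorem 1.1. ∎
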